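\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[authoryear,round]{natbib}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\setlist[enumerate]{label=(\arabic*)}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\ind}{\mathbf 1}
\newcommand{\wto}{\rightsquigarrow}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
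\newcommand{\dK}{d_{\mathrm K}}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\Ent}{Ent}

\title{On the necessity of asymptotic normality for bootstrap consistency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Efron's bootstrap is consistent for a linear statistic only if that statistic is asymptotically normal. We prove the same conclusion for every measurable statistic of an i.i.d.\ sample. No smoothness, symmetry, moments, or rate of convergence are assumed, and the sampling distribution need not have a limit. The result holds for all exchangeable resampling schemes that omit a positive fraction of the data. It follows from a convolution theorem for resampling. If the bootstrap error has a nonrandom limit law $M$, then the statistic is concentrated, and its limit laws are normal unless $eM$ dominates a nontrivial translate of $M$. This exception is exact. Asymptotic linearity, in contrast, is not necessary: a statistic with a consistent bootstrap can have a fraction $e-3+2/e\approx0.454$ of its variance in nonlinear terms, and no more. For the jackknife histogram with a proportional subsample, linearity is necessary.
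\end{abstract}

\section{Introduction}\label{sec:intro}

The bootstrap of \citet{Efron1979} estimates the law of an estimation error $T_n-\theta_n$ by the conditional law of $T_n^*-T_n$, where $T_n^*$ is the statistic recomputed on a resample. For averages, its range of validity is known exactly. Following work on the sample mean by \citet{GineZinn1989}, \citet{CsorgoMason1989} and \citet{Hall1990}, \citet{Mammen1992} proved that the bootstrap is consistent for a linear statistic $n^{-1}\sum_ig_n(X_i)$ if and only if a normal approximation is valid.

Necessity of asymptotic normality is also used as a working rule for nonlinear statistics; see, for example, \citet[Section 2.1]{Horowitz2019}. The familiar failures for extremes, boundary parameters and cube-root estimators agree with the rule. To our knowledge, whether it is true for general statistics has remained open. We prove that it is. We also describe the limits that are possible when the bootstrap converges to an incorrect law, and we determine how far from linear a statistic with a consistent bootstrap can be.

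A Gaussian caricature shows the mechanism. Let the statistic be $s(G)$, where $G$ is standard normal. Let the resample reveal only $G+\zeta$, with independent $\zeta\sim N(0,1/\kappa)$, and let the resampled statistic be $u(G+\zeta)$. Suppose that $u(x+\zeta)-s(x)$ has the same characteristic function $\varphi$ for every value $x$ of $G$. A change of measure gives
\begin{equation}\label{eq:intro}
\varphi(t)e^{\ii ts(x)}=\E\big[e^{\ii tu(\zeta)}e^{\kappa x\zeta-\kappa x^2/2}\big].
\end{equation}
The right side is entire in $x$ and bounded on horizontal lines. The left side has constant modulus for real $x$. These properties force $s$ to be affine, so the statistic is normal.

The passage from a common error law to linearity, by a tilt identity and analytic continuation, is the idea we take from \citet{Xu2026}. That paper applies it to estimators that are regular along cones of local alternatives, building on \citet{vdV1991} and \citet{HiranoPorter2012}. Our setting has a single distribution and no local alternatives. We instead hold the sample fixed and perturb the probabilities with which its observations are resampled. Each sample then carries its own local experiment, in which we may choose directions that depend on the data.

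Two features of general statistics are missing from \eqref{eq:intro}. First, a single observation can have a nonvanishing effect. We show that this requires the bootstrap limit to have a tail at least as heavy as an exponential. We also show that a nonrandom bootstrap limit forces the sampling limit to have lighter tails than every exponential. When the two limits agree, such observations are therefore excluded. Second, no Gaussian vector of fixed dimension need determine the statistic. The continuation argument then gives something weaker than linearity, namely that a matrix of second differences vanishes in operator norm. This is enough for normality.

The closest earlier results restrict the form of the statistic or the model. \citet{GineZinn1990} prove a converse for empirical processes, and \citet{JanssenPauls2003} treat linear statistics under general resampling weights. Building on \citet{Dumbgen1993}, \citet{FangSantos2019} prove necessity of a Gaussian limit for Hadamard directionally differentiable functions of an asymptotically Gaussian estimator that can itself be bootstrapped. \citet{Beran1997} relates bootstrap convergence in locally asymptotically normal models to local equivariance and the convolution theorem. \citet{AusternSyrgkanis2020} study nonlinear statistics under stability conditions on three derivatives. Our main theorem assumes only that the statistic is measurable.

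Section~\ref{sec:setting} defines the resampling schemes and states the normality theorem. Section~\ref{sec:convolution} gives the convolution theorem behind it, and Section~\ref{sec:linear} studies linear approximation. Sections~\ref{sec:applications} and~\ref{sec:discussion} contain applications and discussion. The appendices give the proofs and the extremal constructions.

\section{Statistical model, resampling, and the normality theorem}\label{sec:setting}

The only properties of the bootstrap that we use are that it treats the observations symmetrically and leaves some of them out. We first express these properties as an assumption and then state the main result.

\subsection{Statistical model and resampling schemes}

For each $n$, let $X=(X_1,\dots,X_n)$ be i.i.d.\ with law $P_n$ on a standard Borel space. Both the law and the space may depend on $n$. A \emph{statistic} is any measurable real function $T_n=T_n(X)$. We write $m_n$ for a median of $T_n$, and $P^*$, $\E^*$, $\Law^*$ for probability, expectation and law given $X$. Weak convergence is denoted by $\wto$. In all statements, $n$ may be restricted to an infinite set of integers.

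\begin{assumption}[incomplete resampling]\label{ass:scheme}
The resampled statistic has the form
\[
T_n^*=V_n\big(\xi_n;X_{\pi(1)},\dots,X_{\pi(D_n)}\big).
\]
Here $V_n$ is measurable, $\pi$ is a uniform permutation of $\{1,\dots,n\}$, the variables $X,\pi,\xi_n$ are independent, and $D_n\le n$ is a function of $\xi_n$. For some $\rho\in(0,1)$ and every $\epsilon>0$, $P\{D_n>(\rho+\epsilon)n\}\to0$. We put $\kappa:=\rho/(1-\rho)$.
\end{assumption}

For Efron's bootstrap, $T_n^*=T_n(X_1^*,\dots,X_n^*)$. The variable $\xi_n$ records which draws have equal indices, and $D_n$ counts the distinct indices. Thus $\rho=1-1/e$ and $\kappa=e-1$. Drawing $m$ observations with $m/n\to c>0$ gives $\rho=1-e^{-c}$ with replacement, and $\rho=c$ without replacement when $c<1$. The assumption imposes no relation between $V_n$ and $T_n$. In particular, it is preserved by nonrandom shifts and rescalings of $T_n^*$.

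\subsection{The normality theorem}

Let $\dK$ be the Kolmogorov distance. Fix real numbers $\theta_n$ and positive multipliers $c_n$ that are bounded away from zero and infinity. Efron's bootstrap uses $c_n=1$.

\begin{definition}\label{def:consistent}
The resampling scheme is \emph{consistent} for $T_n$ if
\[
\dK\big(\Law^*\{c_n(T_n^*-T_n)\},\ \Law(T_n-\theta_n)\big)\to0\quad\text{in probability}.
\]
\end{definition}

The definition is invariant under rescaling, so it requires no rate of convergence. Below, $N(\mu,0)$ is the point mass $\delta_\mu$.

\begin{theorem}[normality]\label{thm:main}
Suppose Assumption~\ref{ass:scheme} holds. The scheme is consistent for $T_n$ if and only if there are constants $\mu_n\in\R$ and $\sigma_n\ge0$ such that
\[
\dK\big(\Law(T_n-\theta_n),N(\mu_n,\sigma_n^2)\big)\to0
\quad\text{and}\quad
\dK\big(\Law^*\{c_n(T_n^*-T_n)\},N(\mu_n,\sigma_n^2)\big)\to0,
\]
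the latter in probability. In particular, every statistic for which Efron's bootstrap is consistent is asymptotically normal.
\end{theorem}

Theorem~\ref{thm:main} removes linearity from the necessity theorem of \citet{Mammen1992} for i.i.d.\ triangular arrays. Consistency is required only at the given sequence $P_n$, with no uniformity over neighboring distributions. To first order, a consistent bootstrap of $T_n-\theta_n$ supplies two numbers, a bias and a standard deviation.

\section{Resampling limits and the convolution theorem}\label{sec:convolution}

Consistency asks that the resampling law stop depending on the sample, and also that it match the sampling law. We now study the first requirement alone. In this section and the next, any normalization is absorbed into $T_n$ and $T_n^*$.

\subsection{Regularity and rigidity}

\begin{definition}\label{def:regular}
$T_n$ is \emph{regular under resampling, with limit $M$}, if $\Law^*(T_n^*-T_n)\wto M$ in probability for a nonrandom probability law $M$ on $\R$.
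\end{definition}

This is regularity in the sense of efficiency theory, with the sample as the parameter and $T_n^*$ as an estimator of $T_n$. Its consequences depend on the following property of $M$.

\begin{definition}\label{def:rigid}
A probability law $M$ is \emph{$\rho$-rigid} if the inequality of measures $M*\delta_a\le M/(1-\rho)$ holds only for $a=0$.
\end{definition}

Every law with exponential moments of all orders is $\rho$-rigid. Indeed, integrating $e^{sx}$ against the inequality gives $e^{sa}\le1/(1-\rho)$ for all $s\in\R$. The Laplace law is not $\rho$-rigid.

\subsection{The convolution theorem}

\begin{theorem}[convolution]\label{thm:conv}
Suppose Assumption~\ref{ass:scheme} holds and $T_n$ is regular under resampling with limit $M$.
\begin{enumerate}
\item The sequence $T_n-m_n$ is tight, and each of its limit laws $L$ satisfies $\int e^{s\abs x}L(dx)<\infty$ for every $s>0$.
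\item If $M$ is $\rho$-rigid, each such $L$ equals $N(0,\sigma^2)$ for some $\sigma\ge0$.
\item In that case $M=N(0,\sigma^2/\kappa)*M'$ for a probability law $M'$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:conv} explains Theorem~\ref{thm:main}. Under consistency, $M$ is an affine image of $L$. Part (1) then makes $M$ rigid, and part (2) makes $L$ normal. Part (3) limits the error of an inconsistent bootstrap: a rigid nonrandom limit of Efron's bootstrap understates the asymptotic variance by a factor of at most $e-1$.

\subsection{Attainable limits}

For Efron's bootstrap, neither the rigidity condition nor the Gaussian factor can be improved.

\begin{proposition}[attainment]\label{prop:attain}
Consider Efron's bootstrap with observations uniform on $[0,1]$.
\begin{enumerate}
\item If $M$ is not $(1-1/e)$-rigid, some statistic is regular under resampling with limit $M$ and converges in law to a nondegenerate two-point distribution.
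\item For every $\sigma\ge0$ and every law $M'$, some statistic is regular under resampling with limit $N(0,\sigma^2/(e-1))*M'$ and converges in law to $N(0,\sigma^2)$.
\end{enumerate}
\end{proposition}

Proposition~\ref{prop:attain} shows that a bootstrap limit $M$ forces asymptotic normality exactly when no nontrivial translate of $M$ is dominated by $eM$. For such $M$, Theorem~\ref{thm:conv} lists all possible sampling limits.

\section{Linear approximation under resampling regularity}\label{sec:linear}

The usual proofs of bootstrap consistency begin with a linear expansion of the statistic. We ask next whether such an expansion is necessary. Write $[x]_R=\max\{-R,\min(x,R)\}$ and define the \emph{nonlinear variance}
\[
\nu:=\limsup_{R\to\infty}\ \limsup_{n\to\infty}\ \inf_{\psi\in L_2(P_n)}
\E\Big([T_n-m_n]_R-\sum_{i=1}^n\psi(X_i)\Big)^2.
\]
Truncation avoids moment assumptions. If $\nu=0$ and $T_n-m_n$ is tight, a diagonal choice of $R$ shows that $T_n$ is \emph{asymptotically linear}: $T_n=\sum_i\psi_n(X_i)+o_P(1)$ for some functions $\psi_n$.

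\begin{theorem}[nonlinear variance]\label{thm:linear}
Suppose Assumption~\ref{ass:scheme} holds, $T_n-m_n\wto N(0,\sigma^2)$, and $T_n$ is regular under resampling with a limit of finite variance $\tau^2$. Then
\[
\nu\le\rho\,(\kappa\tau^2-\sigma^2).
\]
In particular, $T_n$ is asymptotically linear if $\tau^2=\sigma^2/\kappa$.
\end{theorem}

Theorem~\ref{thm:linear} bounds the nonlinear part of the statistic by the variance of the convolution residual $M'$. A consistent Efron bootstrap has $\tau=\sigma$, which leaves room for such a residual.

\begin{proposition}[sharp bound for Efron's bootstrap]\label{prop:sharp}
If Efron's bootstrap is consistent for $T_n$ and $T_n-\theta_n\wto N(\mu,1)$, then
\[
\nu\le e-3+2/e=0.4540\ldots
\]
Equality holds for a symmetric statistic of uniform observations that is not asymptotically linear.
\end{proposition}

Thus consistency does not imply asymptotic linearity, but it does require more than half of the variance to be linear.

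\section{Applications}\label{sec:applications}

\subsection{Vector and process limits}

\begin{corollary}\label{cor:banach}
Let $T_n$ and $T_n^*$ take values in a separable Banach space and satisfy Assumption~\ref{ass:scheme}. Suppose that $r_n(T_n-\theta_n)\wto L$ and that $\Law^*\{c_nr_n(T_n^*-T_n)\}\wto L$ in probability, for nonrandom $r_n$ and $\theta_n$. Then $L$ is Gaussian.
\end{corollary}

This follows by applying Theorem~\ref{thm:conv}(1)--(2) to each continuous linear functional, along a subsequence on which $c_n$ converges. For the schemes considered here, it gives the Gaussianity conclusion of \citet{FangSantos2019} without a first-stage estimator or a directional derivative.

\subsection{Estimators with nonstandard limits}

Bootstrap failure was established separately for sample extremes \citep{BickelFreedman1981}, parameters on a boundary \citep{Andrews2000}, the maximum score estimator \citep{AbrevayaHuang2005}, and the Grenander estimator \citep{Sen2010}. By Corollary~\ref{cor:banach}, the non-normal sampling limit alone implies failure in each case. The same holds for any other estimator with a non-normal limit, and for every resample size proportional to $n$ that Assumption~\ref{ass:scheme} allows. Hence the requirement $m/n\to0$ in subsampling \citep{PolitisRomano1994} cannot be replaced by a small positive limiting fraction for any such estimator.

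When the limit is exponential, chi-square, Gumbel, or non-Gaussian stable, Theorem~\ref{thm:conv}(1) says more. The normalized resampling law then has no nonrandom limit at all.

\subsection{The jackknife histogram}

The jackknife histogram of \citet{Wu1990} draws $m$ observations without replacement and uses the multiplier $c_n=\{m/(n-m)\}^{1/2}$.

\begin{corollary}\label{cor:jack}
Let $m/n\to\rho\in(0,1)$. If the jackknife histogram is consistent for $T_n$, with $\sigma_n>0$ in Theorem~\ref{thm:main}, then $T_n/\sigma_n$ is asymptotically linear.
\end{corollary}

Indeed, $c_n^2\to\kappa$, so Theorem~\ref{thm:linear} applies to $T_n/\sigma_n$ and $(T_n^*-\mu_n/c_n)/\sigma_n$ with $\sigma=1$ and $\tau^2=1/\kappa$. The statistic of Proposition~\ref{prop:sharp} therefore has a consistent bootstrap but no consistent half-sampling distribution, whatever function is evaluated on the half sample.

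\section{Discussion}\label{sec:discussion}

\subsection{Relation to the earlier convolution and normal approximation arguments}

Lemma~\ref{lem:tilt} follows the tilt and convolution lemmas of \citet{Xu2026}. Its final complex substitution is the classical characteristic-function proof of H\'ajek's theorem. In \citet{Xu2026}, positive homogeneity of the directional derivative turns analyticity into linearity. We have no derivative, and use the growth of the entire function instead.

The principle that a small Hessian yields a normal limit underlies the second-order Poincar\'e inequalities of \citet{Chatterjee2009} and \citet{LPS2016}. We use that principle in a direct argument, which ends in the functional equation of the Kac--Bernstein theorem. Concentration comes from Herbst's argument and the entropy inequality of \citet{Wu2000}. The alternating weights in Proposition~\ref{prop:attain} are those of \citet{GoodToulmin1956}. The use of Hoeffding's decomposition to study bootstrap validity goes back to unpublished lectures of van Zwet, which we have not consulted.

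\subsection{Scope and further questions}

Asymptotic normality of the statistic is not sufficient for consistency, as matching estimators show \citep{AbadieImbens2008}. The results also concern differences $T_n^*-T_n$ with nonrandom scaling. A nonlinear function of such a difference, for instance its norm, can have a consistently estimated non-normal law. So can a statistic whose resampled version is centered at its bootstrap mean \citep{AusternSyrgkanis2020}.

The restriction $\rho<1$ cannot be dropped from Assumption~\ref{ass:scheme}. A scheme that sees all the data could set $T_n^*=T_n+\xi_n$ with an arbitrary law for $\xi_n$. A converse for the Bayesian bootstrap would therefore need a condition linking $T_n^*$ to $T_n$. Non-identically distributed observations and block resampling of dependent data are not treated here.

\appendix

\section{Proofs of the convolution and normality results}\label{app:proofs}

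Put $S_n=T_n-m_n$ and $U_n=T_n^*-m_n$. For vectors, $\abs\cdot$ is the Euclidean norm. For matrices, $\norm\cdot_\op$ and $\norm\cdot_\HS$ are the operator and Hilbert--Schmidt norms.

\subsection{Poisson and thinning lemmas}

A \emph{configuration} $\omega$ is a finite unordered list of observations, labeled arbitrarily. A \emph{functional} is a bounded measurable complex function of $\omega$. Define
\[
\nabla_iF(\omega)=F(\omega)-F(\omega\setminus i),\qquad
\nabla_B=\prod_{i\in B}\nabla_i,\qquad \nabla F=(\nabla_iF)_{i\in\omega},
\]
and write $\nabla_{ij}=\nabla_i\nabla_j$ for $i\ne j$. Extend $X$ to an infinite i.i.d.\ sequence, and let $N$ be an independent Poisson variable of mean $n$. Then $\eta=(X_1,\dots,X_N)$ is a Poisson process with intensity $\lambda=nP_n$. With $D_xF(\omega)=F(\omega\cup x)-F(\omega)$, put
\[
\langle F,G\rangle_m=\frac1{m!}\int\E[D_{x_1}\cdots D_{x_m}F(\eta)]\,\E[D_{x_1}\cdots D_{x_m}G(\eta)]\,d\lambda^m,
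\qquad W_m(F)=\langle F,\bar F\rangle_m .
\]

We use three published results. The Mecke formula \citep[Theorem 4.4]{LastPenrose2017} states that
\[
\E\sum_{B\subseteq\eta,\,\abs B=k}f(\eta\setminus B,B)=\frac1{k!}\int\E f(\eta,\{x_1,\dots,x_k\})\,d\lambda^k
\]
for bounded measurable $f$. The Fock space isometry \citep[Theorem 18.6]{LastPenrose2017} states that $\E[F(\eta)G(\eta)]=\sum_{m\ge0}\langle F,G\rangle_m$. Finally, let $\Phi(v)=v\log v$. For positive $F$, \citet[Theorem 1.1]{Wu2000} proves
\[
\Ent F:=\E\Phi(F)-\Phi(\E F)\le\E\int\{D_x\Phi(F)-\Phi'(F)D_xF\}\,\lambda(dx).
\]

\begin{lemma}[Poisson identities]\label{lem:poisson}
Let $F,G,H$ be functionals, with $H$ real.
\begin{enumerate}
\item For $y\ge0$, $\E\sum_By^{\abs B}\abs{\nabla_BF(\eta)}^2=\sum_m(1+y)^mW_m(F)$. Moreover,
\[
\E\abs{F-\E F}^2\le\sum_mmW_m(F)=\E\abs{\nabla F}^2 .
\]
\item Let $\eta_0,\eta_1,\eta_2$ be independent Poisson processes with intensities $u\lambda$, $(1-u)\lambda$, $(1-u)\lambda$. Put $\eta=\eta_0\cup\eta_1$, $\eta'=\eta_0\cup\eta_2$ and $c(u)=\E[F(\eta)G(\eta')]$. Then $c$ is continuously differentiable on $[0,1]$, $\abs{c'}^2\le\E\abs{\nabla F}^2\,\E\abs{\nabla G}^2$, and
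\[
uc'(u)=\E\sum_{i\in\eta_0}\nabla_iF(\eta)\nabla_iG(\eta').
\]
\item For $s\in\R$, $\Ent e^{sH}\le s^2\,\E\big[e^{sH}\abs{\nabla H}^2e^{\abs s\abs{\nabla H}}\big]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply the isometry to $D_{x_1}\cdots D_{x_k}F$ and integrate over $x_1,\dots,x_k$. The Mecke formula gives $\E\sum_{\abs B=k}\abs{\nabla_BF}^2=\sum_m\binom mkW_m(F)$, and both claims follow.

(2) Condition on $\eta_0$ and use the isometry for $\eta_0$. This gives $c(u)=\sum_mu^m\langle F,G\rangle_m$, so (1) and Cauchy--Schwarz give differentiability and the bound. The same expansion for $D_xF$ and $D_xG$ yields $c'(u)=\int\E[D_xF(\eta)D_xG(\eta')]\,\lambda(dx)$. Now apply the Mecke formula to $\eta_0$.

(3) By convexity of $\Phi$, the integrand in Wu's inequality is at most $D_xF\,D_x\log F$. For $F=e^{sH}$, the Mecke formula bounds the entropy by $\E\sum_ie^{sH}s\nabla_iH(1-e^{-s\nabla_iH})$. Use $v(1-e^{-v})\le v^2e^{\abs v}$.
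\end{proof}

For a vector $h$ indexed by the points of $\omega$, define
\[
F^\sharp(\omega,h)=\sum_B\nabla_BF(\omega)\prod_{i\in B}h_i .
\]
This is the unique multilinear polynomial with $F^\sharp(\omega,-\ind_C)=F(\omega\setminus C)$ for all $C$. Let $b_i$ be independent Bernoulli variables with mean $r\in(0,1)$, and let $\omega_b$ consist of the points with $b_i=1$. Call $F$ \emph{$r$-thinned with bound $K$} if $F(\omega)=\E g(\omega_b)$ for a functional $g$ with $\abs g\le K$.

\begin{lemma}[thinning]\label{lem:thin}
Let $F$ and $F'$ be $r$-thinned and $r'$-thinned, with bounds $K$ and $K'$.
\begin{enumerate}
\item For every $\omega$ and every complex $h$,
\begin{equation}\label{eq:tilt}
F^\sharp(\omega,h)=\E\Big[g(\omega_b)\prod_i\Big(1+h_i\frac{b_i-r}{1-r}\Big)\Big],
\qquad
\sum_B\Big(\frac{1-r}r\Big)^{\abs B}\abs{\nabla_BF(\omega)}^2\le K^2 .
\end{equation}
\item The product $FF'$ is $(r+r'-rr')$-thinned with bound $KK'$.
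\item Let $r,r'$ lie in a compact subset of $(0,1)$. There is a constant $C$, depending only on that subset, such that for real $h$ with $\norm h_\infty\le1/C$,
\[
\abs{(FF')^\sharp(\omega,h)-F^\sharp(\omega,h)F'^\sharp(\omega,h)}\le CKK'\norm h_\infty .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) When all $r_i:=r(1+h_i)$ lie in $[0,1]$, the product in \eqref{eq:tilt} is the likelihood ratio for retaining point $i$ with probability $r_i$. At $h=-\ind_C$ the expectation is therefore $F(\omega\setminus C)$. It is multilinear in $h$, which proves the identity. Comparing coefficients gives
\[
\nabla_BF=\E\Big[g(\omega_b)\prod_{i\in B}\frac{b_i-r}{1-r}\Big].
\]
These products are orthogonal with squared norms $\{r/(1-r)\}^{\abs B}$, so Bessel's inequality gives the bound.

(2) The union of two independent thinnings is a thinning at rate $r+r'-rr'$. Given the union, the pair is obtained by marking its points independently, without reference to the omitted points.

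(3) For small $\norm h_\infty$, the $r_i$ lie in a fixed compact subset of $(0,1)$. Write $\E_h$ for expectation under these retention probabilities. Differentiation in $h$ gives
\[
\partial_BF^\sharp(\omega,h)=\E_h\Big[g(\omega_b)\prod_{i\in B}\frac{r(b_i-r_i)}{r_i(1-r_i)}\Big].
\]
By Bessel's inequality, $\sum_Bk^{-\abs B}\abs{\partial_BF^\sharp}^2\le K^2$ for a constant $k$, and likewise for $F'$. Next,
\[
(FF')^\sharp=\sum_B\partial_BF^\sharp\,\partial_BF'^\sharp\prod_{i\in B}\{-h_i(1+h_i)\}.
\]
In one variable, the right side is affine and agrees with the product at $0$ and $-1$. The general case follows by bilinearity from the case of monomials, which factorizes over the variables. If $\norm h_\infty\le1$ and $2k\norm h_\infty\le1$, Cauchy--Schwarz bounds the terms with $B\ne\emptyset$ by $2k\norm h_\infty KK'$.
\end{proof}

\begin{lemma}[Poissonization]\label{lem:poissonize}
Under Assumption~\ref{ass:scheme}, there are $\rho_n\to\rho$ and Markov kernels $q_n$ from configurations to $\R$ with the following property. If $Q_n(\omega)=\E q_n(\omega_b)$, with thinning at rate $\rho_n$, then
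\begin{equation}\label{eq:poissonize}
\sup_{\abs f\le1}\ \E\Big|\int f\,dQ_n(\eta)-\E^*f(U_n)\Big|\to0 .
\end{equation}
Also $P(D_n>\rho_nn)\to0$, and for every $\omega$ and $i\in\omega$,
\begin{equation}\label{eq:dominate}
Q_n(\omega\setminus i)\le Q_n(\omega)/(1-\rho_n).
\end{equation}
\end{lemma}

\begin{proof}
Choose $\epsilon_n\to0$ with $\epsilon_n\ge n^{-1/4}$ and $P\{D_n>(\rho+\epsilon_n)n\}\to0$. Put $\rho_n=\rho+2\epsilon_n$ and $p_d=P(D_n=d)$. For $\abs\omega\ge d$, let $\Pi_d(\omega)$ be the law of $V_n-m_n$ given $D_n=d$, when the $d$ data arguments are drawn from $\omega$ without replacement. Then $\Law^*(U_n)=\sum_dp_d\Pi_d(X)$. Define
\[
q_n(\omega)=\sum_{d\le\abs\omega}p_d\Pi_d(\omega)+P(D_n>\abs\omega)\,\delta_0 .
\]
Given $\abs{\omega_b}=k\ge d$, the mean of $\Pi_d(\omega_b)$ is $\Pi_d(\omega)$. The size of $\eta_b$ is Poisson with mean $n\rho_n$, so it exceeds $(\rho+\epsilon_n)n$ with probability tending to one. Up to errors that vanish in expected total variation, we may therefore replace $Q_n(\eta)$ and $\Law^*(U_n)$ by the sums of $p_d\Pi_d(\eta)$ and $p_d\Pi_d(X)$ over $d\le(\rho+\epsilon_n)n$. We may also restrict to $\abs{N-n}\le n^{2/3}$.

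For $\abs f\le1$, the variable $\mathbb U_{d,l}=\int f\,d\Pi_d(X_1,\dots,X_l)$ is a U-statistic of order $d$ whose kernel is bounded by one. Let $w_j$ be the squared norm of the order-$j$ part of the Hoeffding decomposition of that kernel, so that $\sum_{j\ge0}w_j\le1$. The order-$j$ part of $\mathbb U_{d,l}$ has squared norm
\begin{equation}\label{eq:hoeffding}
w_j\binom dj\Big/\binom lj\le w_j(d/l)^j .
\end{equation}
U-statistics form a reverse martingale. Hence, for $d\le l\le l'$,
\[
\E\abs{\mathbb U_{d,l}-\mathbb U_{d,l'}}^2=\E\abs{\mathbb U_{d,l}}^2-\E\abs{\mathbb U_{d,l'}}^2
\le\max_{j\le d}\,(d/l)^j\Big\{1-\binom lj\Big/\binom{l'}j\Big\}.
\]
Take $\{l,l'\}=\{n,N\}$. The ratio $d/l$ stays below a constant less than one, and the expression in braces tends to zero for each fixed $j$. The bound thus vanishes uniformly, which proves \eqref{eq:poissonize}. Conditioning on $b_i=0$ gives \eqref{eq:dominate}.
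\end{proof}

We write $\kappa_n=\rho_n/(1-\rho_n)$ from now on.

\subsection{Concentration}

\begin{lemma}[exponential moments]\label{lem:conc}
Suppose Assumption~\ref{ass:scheme} holds, and put $\epsilon_0=(1-\rho)/4$. Suppose that $P^*(\abs{U_n-S_n}>1)\le\epsilon_0$ with probability tending to one. Then, for every $s>0$,
\[
\sup_{R>0}\ \limsup_n\ \E\exp\big(s\abs{[S_n]_R}\big)<\infty .
\]
In particular, $S_n$ is tight and its limit laws have exponential moments of all orders.
\end{lemma}

\begin{proof}
\emph{Step 1: a smooth proxy for the statistic.}
Fix $R$. Let $J$ equal $0$ on $[0,1/3]$, equal $1$ on $[2/3,1]$, and be linear in between. Put
\[
p_x(\omega)=Q_n(\omega)((x,\infty)),\qquad \hat p_x=P^*(U_n>x),\qquad
H(\omega)=\int_{-R}^RJ(p_x(\omega))\,dx-R .
\]
By \eqref{eq:poissonize}, $\int_{-R}^R\abs{p_x(\eta)-\hat p_x}\,dx\to0$ in probability. On the event in the hypothesis, $\hat p_x\le\epsilon_0$ for $x>S_n+1$ and $\hat p_x\ge1-\epsilon_0$ for $x<S_n-1$. Thus $J(\hat p_x)=\ind\{x<S_n\}$ whenever $\abs{x-S_n}>1$, and
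\begin{equation}\label{eq:proxy}
\abs{H(\eta)-[S_n]_R}\le1+o_P(1).
\end{equation}

\emph{Step 2: the gradient of the proxy.}
Let $I(\omega)$ be the set of $x\in[-R,R]$ at which both $p_x(\omega)$ and $1-p_x(\omega)$ exceed $(1-\rho_n)/3$. For all other $x\in[-R,R]$, \eqref{eq:dominate} shows that $\nabla_iJ(p_x)=0$ for every $i$. By \eqref{eq:tilt}, $\abs{\nabla p_x}\le\sqrt{\kappa_n}$. Minkowski's inequality gives
\[
\abs{\nabla H(\omega)}\le3\sqrt{\kappa_n}\,\mathrm{Leb}(I(\omega))\le6R\sqrt{\kappa_n}.
\]
Since $\epsilon_0<(1-\rho)/3$, Step 1 shows that $\mathrm{Leb}(I(\eta))\le2+o_P(1)$. Hence $P\{\abs{\nabla H(\eta)}>B_0\}\to0$ for $B_0=7\sqrt\kappa$, a constant that does not depend on $R$.

\emph{Step 3: Herbst's argument.}
For fixed $R$, both $H$ and $\abs{\nabla H}$ are bounded uniformly in $n$. Lemma~\ref{lem:poisson}(3) therefore gives
\[
\frac d{ds}\Big\{\frac1s\log\E e^{sH}\Big\}=\frac{\Ent e^{sH}}{s^2\,\E e^{sH}}\le B_0^2e^{sB_0}+o(1),
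\]
uniformly for $s$ in bounded subsets of $(0,\infty)$. Integrate from zero, argue in the same way for $-H$, and use \eqref{eq:proxy}. This yields
\[
\limsup_n\E\exp\big(s\abs{[S_n]_R-\E H}\big)\le C_s:=2\exp(s+s^2B_0^2e^{sB_0}).
\]
Zero is a median of $[S_n]_R$, so $\limsup_ne^{s\abs{\E H}}\le2C_s$. The assertion follows with the bound $2C_s^2$. Markov's inequality gives tightness, and monotone convergence in $R$ gives the moments of the limit laws.
\end{proof}

\subsection{Tilting and analytic continuation}

In this subsection the hypotheses of Theorem~\ref{thm:conv} hold, and $\varphi$ is the characteristic function of $M$. Lemma~\ref{lem:conc} applies after dividing both statistics by a large constant. Hence $S_n$ and $U_n$ are tight.

Define $F_t(\omega)=\int e^{\ii tx}\,Q_n(\omega)(dx)$, suppressing the dependence on $n$. This functional is $\rho_n$-thinned with bound one. Regularity and \eqref{eq:poissonize} give
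\begin{equation}\label{eq:cf}
F_t(\eta)=\varphi(t)e^{\ii tS_n}+o_P(1).
\end{equation}
Let $\Theta$ be the countable set of finite tuples $\mathbf t=(t_1,\dots,t_k)$ of rationals with sum zero. Put
\[
G_{\mathbf t}=\prod_jF_{t_j}-\prod_j\varphi(t_j).
\]
Call a nonrandom sequence of configurations $\omega_n$, indexed by any infinite set of $n$, \emph{typical} if the laws $Q_n(\omega_n)$ are tight and
\begin{equation}\label{eq:typical}
\sup_{\abs h\le A}\abs{G_{\mathbf t}^\sharp(\omega_n,h)}\to0\qquad\text{for all }\mathbf t\in\Theta\text{ and }A<\infty .
\end{equation}
The supremum is over complex vectors. This uniformity is what allows the direction of a tilt to depend on the sample.

\begin{lemma}[typical sequences]\label{lem:typical}
\leavevmode
\begin{enumerate}
\item If functionals $\Gamma_n$ satisfy $\Gamma_n(\omega_n)\to0$ along every typical sequence, then $\Gamma_n(\eta)\to0$ in probability.
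\item Deleting one point from each term of a typical sequence gives a typical sequence.
\item If a law $\mu$ satisfies $\prod_j\hat\mu(t_j)=\prod_j\varphi(t_j)$ for all $\mathbf t\in\Theta$, it is a translate of $M$. In particular, along a typical sequence every limit point of $Q_n(\omega_n)$ is a translate of $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix $G=G_{\mathbf t}$. By \eqref{eq:cf}, $\E\abs{G(\eta)}^2\to0$. By Lemma~\ref{lem:thin}(2), $G$ is $r_n$-thinned with bound $2$, where $r_n=1-(1-\rho_n)^k$. Lemma~\ref{lem:poisson}(1) and \eqref{eq:tilt} give $\sum_mr_n^{-m}W_m(G)\le4$. Choose $y>0$ with $(1+y)^2\le1/r_n$ for all large $n$, and put $\mathcal N_{\mathbf t}=\sum_By^{\abs B}\abs{\nabla_BG}^2$. By Cauchy--Schwarz,
\[
\E\,\mathcal N_{\mathbf t}(\eta)=\sum_m(1+y)^mW_m(G)\le2\big(\E\abs{G(\eta)}^2\big)^{1/2}\to0,
\qquad
\abs{G^\sharp(\omega,h)}^2\le\mathcal N_{\mathbf t}(\omega)\,e^{\abs h^2/y}.
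\]
Since $\Theta$ is countable, there are sets of configurations, of probability tending to one, from which every selection $\omega_n$ satisfies \eqref{eq:typical}.

By \eqref{eq:poissonize}, the mean measures $\E Q_n(\eta)$ are tight. Given $\delta>0$, choose $A_j$ so that they all give mass at most $\delta4^{-j}$ to $\{\abs x>A_j\}$. With probability at least $1-\delta$, $Q_n(\eta)$ then gives mass at most $2^{-j}$ to that set for all $j\ge1$. If $P\{\abs{\Gamma_n(\eta)}>\delta\}\ge2\delta$ for infinitely many $n$, these three events eventually intersect. Choosing $\omega_n$ in the intersection contradicts the hypothesis.

(2) Tightness follows from \eqref{eq:dominate}. The value $G^\sharp(\omega\setminus i,h)$ equals $G^\sharp(\omega,\cdot)$ at the vector that extends $h$ by $h_i=-1$. This gives \eqref{eq:typical}.

(3) Let $Y_0,Y_1,\ldots$ be i.i.d.\ $\mu$, and let $Y_0',Y_1',\ldots$ be i.i.d.\ $M$. The hypothesis says that $(Y_j-Y_0)_{j\ge1}$ and $(Y_j'-Y_0')_{j\ge1}$ have the same law. Their empirical measures converge almost surely to $\mu*\delta_{-Y_0}$ and $M*\delta_{-Y_0'}$. These two random measures thus have the same law, so some translate of $\mu$ is a translate of $M$. For the last claim, take $h=0$ in \eqref{eq:typical}.
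\end{proof}

For real $h$ with small $\norm h_\infty$, let $Q_n^\sharp(\omega,h)$ be the mean of $q_n(\omega_b)$ when point $i$ is retained with probability $\rho_n(1+h_i)$. By \eqref{eq:tilt}, this probability law has characteristic function $t\mapsto F_t^\sharp(\omega,h)$.

\begin{lemma}[tilt identity and affine response]\label{lem:tilt}
Let $\omega_n$ be typical, and let $h_n$ be real vectors with $\abs{h_n}=1$ and $\norm{h_n}_\infty\to0$. There are $\alpha,\beta\in\R$ and a subsequence along which
\[
Q_n^\sharp(\omega_n,xh_n)\wto M*\delta_{\alpha+\beta x}\quad(x\in\R),
\qquad
F_t^\sharp(\omega_n,zh_n)\to\varphi(t)e^{\ii t(\alpha+\beta z)}\quad(t\in\R).
\]
The second convergence is locally uniform in $z\in\C$. Moreover, $N(0,\beta^2/\kappa)$ is a convolution factor of $M$.
\end{lemma}

\begin{proof}
\emph{Step 1: the limit experiment.}
Thin $\omega_n$ at rate $\rho_n$ and draw $Y_n$ from $q_n((\omega_n)_b)$. Put
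\[
\zeta_i=h_{n,i}\frac{b_i-\rho_n}{1-\rho_n},\qquad \Delta_n=\sum_i\zeta_i,\qquad \Lambda_n(z)=\prod_i(1+z\zeta_i).
\]
The $\zeta_i$ are independent, centered and uniformly small, and $\sum_i\zeta_i^2\to\kappa$ in probability. Hence $\Lambda_n(z)=\exp\{z\Delta_n-\kappa z^2/2+o_P(1)\}$. Along a subsequence, $(Y_n,\Delta_n)\wto(Y,\Delta)$ with $\Delta\sim N(0,\kappa)$. The bound $\E\abs{\Lambda_n(z)}^2\le e^{\kappa_n\abs z^2}$ gives uniform integrability and local boundedness. By \eqref{eq:tilt} and Vitali's theorem,
\begin{equation}\label{eq:limit-tilt}
F_t^\sharp(\omega_n,zh_n)=\E[e^{\ii tY_n}\Lambda_n(z)]\ \to\ f_t(z):=\E\,e^{\ii tY+z\Delta-\kappa z^2/2}
\end{equation}
locally uniformly. The function $f_t$ is entire, and $\abs{f_t(x+\ii y)}\le e^{\kappa y^2/2}$.

\emph{Step 2: equivariance.}
For real $x$, the map $t\mapsto f_t(x)$ is the characteristic function of a law $\mu_x$. This law is the weak limit of $Q_n^\sharp(\omega_n,xh_n)$ and is weakly continuous in $x$. Repeated use of Lemma~\ref{lem:thin}(2)--(3), together with \eqref{eq:typical}, gives $\prod_jf_{t_j}(x)=\prod_j\varphi(t_j)$ for $\mathbf t\in\Theta$. By Lemma~\ref{lem:typical}(3), $\mu_x=M*\delta_{\gamma(x)}$ for a continuous real function $\gamma$.

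\emph{Step 3: continuation.}
Fix $t$ with $\varphi(t)\ne0$, and let $f=f_t/\varphi(t)$. Since $\abs f=1$ on $\R$, the identity $f(z)\overline{f(\bar z)}=1$ holds on $\C$. Thus $f=e^{\ii p}$ for an entire function $p$ that is real on $\R$. The growth bound and the Borel--Carath\'eodory inequality make $p$ a polynomial $p_0+p_1z+p_2z^2$, with real coefficients. Now $\abs{f(x+\ii)}=e^{-p_1-2p_2x}$ is bounded in $x\in\R$, so $p_2=0$. It follows that
\[
\exp\big[\ii t\{\gamma(x+x')-\gamma(x)-\gamma(x')+\gamma(0)\}\big]=1
\]
for all $x,x'$ and all $t$ near zero. Hence $\gamma(x)=\alpha+\beta x$. By the identity theorem, $f_t(z)=\varphi(t)e^{\ii t(\alpha+\beta z)}$ for all $t\in\R$ and $z\in\C$.

\emph{Step 4: the Gaussian factor.}
Substituting $z=-\ii t\beta/\kappa$ in this identity and in the definition of $f_t$ gives
\[
\varphi(t)=e^{-t^2\beta^2/(2\kappa)}\,\E\,e^{\ii t(Y-\alpha-\beta\Delta/\kappa)}.\qedhere
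\]
\end{proof}

\begin{lemma}[first and second differences]\label{lem:hessian}
Let $M$ be $\rho$-rigid. Fix a rational $t$ with $\varphi(t)\ne0$, and put
\[
Z=F_t/\varphi(t),\qquad a_i=\bar Z\,\nabla_iZ,\qquad
A_{ji}(\omega)=a_i(\omega)-a_i(\omega\setminus j)\quad(j\ne i),\qquad A_{ii}=0 .
\]
Then $\abs Z$, $\abs{\nabla Z}$, $\abs a$ and $\norm A_\HS$ are bounded uniformly in $\omega$ and large $n$. Along every typical sequence,
\[
\abs Z\to1,\qquad\norm a_\infty\to0,\qquad\abs{\operatorname{Re}a}\to0,\qquad\norm A_\op\to0 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:tilt}, $\abs Z$, $\abs{\nabla Z}$ and $\sum_{i\ne j}\abs{\nabla_{ij}Z}^2$ are uniformly bounded. Direct expansion gives, for $j\ne i$,
\begin{equation}\label{eq:A}
A_{ji}=\bar Z\,\nabla_{ij}Z+\nabla_j\bar Z\,\nabla_iZ-\nabla_j\bar Z\,\nabla_{ij}Z .
\end{equation}
The uniform bounds follow. Fix a typical sequence $\omega_n$. It suffices to prove each limit along a further subsequence of any given subsequence.

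\emph{Step 1: no observation has a nonvanishing effect.}
Choose any distinct points $i_n,j_n$. By Lemma~\ref{lem:typical}(2)--(3), along a subsequence the laws
\[
Q_n(\omega_n),\qquad Q_n(\omega_n\setminus i_n),\qquad Q_n(\omega_n\setminus\{i_n,j_n\})
\]
converge to translates of $M$. Inequality \eqref{eq:dominate} passes to weak limits, so rigidity makes the three translates equal. The comparison of the first two laws does not need a second point. Consequently
\begin{equation}\label{eq:nojump}
\max_i\abs{\nabla_iZ}\to0,\qquad\max_{i\ne j}\abs{\nabla_{ij}Z}\to0,
\end{equation}
and $\norm a_\infty\to0$.

\emph{Step 2: constant modulus.}
Apply \eqref{eq:typical} with $\mathbf t=(t,-t)$. Its value at zero gives $\abs Z\to1$. Cauchy's estimate for the derivative at zero shows that the vector $\nabla(\abs Z^2)$ tends to zero in Euclidean norm. Since $\nabla_i(\abs Z^2)=2\operatorname{Re}a_i-\abs{\nabla_iZ}^2$, \eqref{eq:nojump} gives $\abs{\operatorname{Re}a}\to0$. Equivalently, $\abs{\nabla\bar Z+\bar Z^2\nabla Z}\to0$.

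Define a complex symmetric matrix by
\[
\mathsf H_{ij}=Z\,\nabla_{ij}Z-\nabla_iZ\,\nabla_jZ\quad(i\ne j),\qquad \mathsf H_{ii}=0 .
\]
The preceding limits, \eqref{eq:A} and \eqref{eq:nojump} give $\norm{A-\bar Z^2\mathsf H}_\HS\to0$. It remains to show that $\norm{\mathsf H}_\op\to0$. We know that $\norm{\mathsf H}_\HS$ is bounded and that $\max_{i,j}\abs{\mathsf H_{ij}}\to0$.

\emph{Step 3: directions with small coordinates.}
Let $h_n$ be real, with $\abs{h_n}\le1$ and $\norm{h_n}_\infty\to0$. We claim that
\begin{equation}\label{eq:diffuse}
h_n^\top\mathsf Hh_n\to0,\qquad\norm{\mathsf Hh_n}_\infty\to0 .
\end{equation}
Both claims are trivial if $\abs{h_n}\to0$, so we may rescale to $\abs{h_n}=1$. By Lemma~\ref{lem:tilt}, $g_n(z)=Z^\sharp(\omega_n,zh_n)$ converges locally uniformly to $e^{\ii t(\alpha+\beta z)}$ along a subsequence. Therefore
\[
h_n^\top\mathsf Hh_n=g_n(0)g_n''(0)-g_n'(0)^2+\sum_ih_{n,i}^2(\nabla_iZ)^2\to0 .
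\]

For the second claim, choose any points $i_n$. The entry $(\mathsf Hh_n)_{i_n}$ does not involve $h_{n,i_n}$, so we may assume $h_{n,i_n}=0$ and again $\abs{h_n}=1$. Apply Lemma~\ref{lem:tilt} to $\omega_n$ and to $\omega_n\setminus i_n$, obtaining $(\alpha,\beta)$ and $(\alpha',\beta')$. Under every tilt $xh_n$, point $i_n$ is still omitted with probability $1-\rho_n$. Hence
\[
Q_n^\sharp(\omega_n\setminus i_n,xh_n)\le Q_n^\sharp(\omega_n,xh_n)/(1-\rho_n).
\]
Rigidity now gives $\alpha'+\beta'x=\alpha+\beta x$ for all $x$. Thus $Z^\sharp(\omega_n,zh_n)-Z^\sharp(\omega_n\setminus i_n,zh_n)\to0$ locally uniformly. Its derivative at zero is $\sum_{j\ne i_n}h_{n,j}\nabla_{i_nj}Z$, which therefore tends to zero. Together with \eqref{eq:nojump}, this gives $(\mathsf Hh_n)_{i_n}\to0$.

\emph{Step 4: arbitrary directions.}
Let $v_n$ be real unit vectors. Label the points so that $\abs{v_{n,i}}$ is nonincreasing in $i$, and extend vectors and matrices by zeros. Along a subsequence, $v_n$ converges coordinatewise to some $v\in\ell_2$. Choose $k_n\to\infty$ so slowly that the vector of the first $k_n$ coordinates of $v_n$ converges to $v$ in $\ell_2$. The remaining part $h_n$ of $v_n$ has $\norm{h_n}_\infty\le k_n^{-1/2}$.

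Let $v^{(k)}$ consist of the first $k$ coordinates of $v$. For fixed $k$, the quadratic form of $\mathsf H$ at $v^{(k)}+h_n$ tends to zero, by \eqref{eq:diffuse} and the entrywise bound. Since $\abs{v_n-v^{(k)}-h_n}\to\abs{v-v^{(k)}}$, we obtain
\[
\limsup_n\abs{v_n^\top\mathsf Hv_n}\le C\abs{v-v^{(k)}},
\]
with $C$ independent of $k$. Let $k\to\infty$. The real and imaginary parts of $\mathsf H$ are real symmetric matrices, so their operator norms tend to zero.
\end{proof}

\subsection{Proofs of the main statements}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
(1) Choose $\ell$ with $M((-\ell,\ell))>1-\epsilon_0$, and apply Lemma~\ref{lem:conc} to $T_n/\ell$ and $T_n^*/\ell$.

(2) Pass to a subsequence with $S_n\wto L$, and let $\varphi_L$ be the characteristic function of $L$. Take $t,Z,a,A$ from Lemma~\ref{lem:hessian}. By Lemma~\ref{lem:typical}(1), the four limits in that lemma hold in probability at a Poisson process of intensity $\lambda$.

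Fix $u\in(0,1)$ and use the coupling of Lemma~\ref{lem:poisson}(2). Unprimed quantities are evaluated at $\eta$, and primed ones at $\eta'$. Define the uniformly bounded variable
\[
\Xi=\sum_{i\in\eta_0}a_ia_i' .
\]
Regard $(\eta_0,\eta_1,\eta_2)$ as one Poisson process on three copies of the sample space. For $j\in\eta_0$,
\[
\nabla_j\Xi=a_ja_j'+\sum_{i\in\eta_0}\big(A_{ji}a_i'+a_iA_{ji}'-A_{ji}A_{ji}'\big).
\]
For $j\in\eta_1$ the difference is $\sum_{i\in\eta_0}A_{ji}a_i'$, and for $j\in\eta_2$ it is $\sum_{i\in\eta_0}a_iA_{ji}'$. Therefore
\[
\abs{\nabla\Xi}\le\norm a_\infty\abs{a'}+\norm A_\op\abs{a'}+\norm{A'}_\op\abs a+\norm A_\op\norm{A'}_\HS .
\]
The right side is bounded and tends to zero in probability. The variance inequality in Lemma~\ref{lem:poisson}(1) gives $\E\abs{\Xi-\E\Xi}^2\to0$.

Put $c_+(u)=\E[ZZ']$ and $c_-(u)=\E[Z\bar Z']$. In Euclidean norm, $\nabla Z=Za+o_P(1)$ and $\nabla\bar Z=-\bar Za+o_P(1)$. Lemma~\ref{lem:poisson}(2) now yields
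\[
uc_+'(u)=(\E\Xi)\,c_+(u)+o(1),\qquad uc_-'(u)=-(\E\Xi)\,c_-(u)+o(1).
\]
Thus $(c_+c_-)'(u)\to0$ for each $u\in(0,1)$. These derivatives are uniformly bounded, so
\[
c_+(1)c_-(1)-c_+(0)c_-(0)=\E Z^2\;\E\abs Z^2-(\E Z)^3\,\E\bar Z\ \to\ 0 .
\]
By \eqref{eq:cf},
\[
\varphi_L(2t)=\varphi_L(t)^3\varphi_L(-t).
\]
This holds for all rational $t$ near zero, and hence on a neighborhood of zero. By (1), $\varphi_L$ is entire. The $m$-th cumulant $k_m$ of $L$ therefore satisfies $\{2^m-3-(-1)^m\}k_m=0$, which forces $k_m=0$ for $m\ge3$. So $L$ is normal. Its mean is zero because zero is a median.

(3) Assume $\sigma>0$. Fix a rational $t\ne0$ with $\varphi(t)\ne0$, and let $0<v<1-e^{-\sigma^2t^2}$. By Lemma~\ref{lem:poisson}(1) and \eqref{eq:cf},
\[
\liminf_n\E\abs{\nabla Z}^2\ge\lim_n\E\abs{Z-\E Z}^2=1-e^{-\sigma^2t^2}.
\]
The bounded functional $(\abs{\nabla Z}^2-v)_+$ thus does not tend to zero in probability. Lemma~\ref{lem:typical}(1) supplies a typical sequence along which $\abs{\nabla Z}^2>v$.

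By Lemma~\ref{lem:hessian}, the unit vectors $h_n=\operatorname{Im}a/\abs{\operatorname{Im}a}$ satisfy $\norm{h_n}_\infty\to0$. Apply Lemma~\ref{lem:tilt} and differentiate at $z=0$ to obtain $\sum_ia_ih_{n,i}\to\ii t\beta$. The sum also equals $\ii\abs{\nabla Z}+o(1)$, so $t^2\beta^2\ge v$. Hence $N(0,v/(\kappa t^2))$ is a factor of $M$. As $v\uparrow1-e^{-\sigma^2t^2}$ and then $t\to0$, this variance tends to $\sigma^2/\kappa$. By L\'evy's continuity theorem, $s\mapsto\varphi(s)e^{s^2\sigma^2/(2\kappa)}$ is a characteristic function.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Sufficiency is the triangle inequality. For necessity, subtract $\theta_n$ from both statistics, so that $\theta_n=0$. It is enough to show that the Kolmogorov distance from $\Law(T_n)$ to the family of normal laws tends to zero along a further subsequence of any subsequence. We may assume $c_n\to c\in(0,\infty)$.

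Let $x_n^-\le m_n\le x_n^+$ be the lower quantiles of $T_n$ at levels $\epsilon_0/3$, $1/2$ and $1-\epsilon_0/3$. For any $\ell_n>0$ with $c_n\ell_n\ge x_n^+-x_n^-$, define
\[
\tilde S_n=\frac{T_n-m_n}{\ell_n},\qquad\tilde U_n=\frac{T_n^*-m_n-m_n/c_n}{\ell_n}.
\]
This pair satisfies Assumption~\ref{ass:scheme}, and consistency reads
\begin{equation}\label{eq:rescaled}
\dK\big(\Law^*(\tilde U_n-\tilde S_n),\ \Law(\tilde S_n/c_n)\big)\to0\quad\text{in probability}.
\end{equation}
We have $P(\abs{\tilde S_n/c_n}>1)\le2\epsilon_0/3$. Lemma~\ref{lem:conc} therefore applies, and $\tilde S_n$ is tight.

Suppose first that $x_n^+>x_n^-$ along a subsequence. Take $\ell_n=(x_n^+-x_n^-)/c_n$, and pass to a subsequence with $\tilde S_n\wto L$. By \eqref{eq:rescaled}, $\tilde S_n$ is regular under resampling, and its limit $M$ is the image of $L$ under $x\mapsto x/c$. By Lemma~\ref{lem:conc}, $M$ has exponential moments of all orders, so it is $\rho$-rigid. Theorem~\ref{thm:conv}(2) shows that $L$ is normal. It is nondegenerate, since two fixed quantiles of $\tilde S_n$ differ by $c_n\to c>0$. P\'olya's theorem gives convergence in $\dK$, and this distance is invariant under increasing affine maps.

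Otherwise $x_n^+=x_n^-$ for all large $n$, and every $\ell_n>0$ is allowed. Choose $\ell_n$ so small that $P(0<\abs{T_n-m_n}\le n\ell_n)\le1/n$. Tightness gives $P(\abs{\tilde S_n}>n)\to0$. Hence $P(T_n=m_n)\to1$, and the conclusion holds with $N(m_n,0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Let $\varphi$ be the characteristic function of the resampling limit, and fix $t\ne0$ with $\varphi(t)\ne0$. In the notation of the proof of Lemma~\ref{lem:poissonize}, take $f(x)=e^{\ii tx}$ and put
\[
\hat Z=\varphi(t)^{-1}\sum_{d\le\rho_nn}p_d\,\mathbb U_{d,n}.
\]
Regularity gives $\E\abs{\hat Z-e^{\ii tS_n}}^2\to0$. Let $z_j$ be the squared norm of the order-$j$ Hoeffding part of $\hat Z$. By \eqref{eq:hoeffding} and convexity, $\sum_{j\ge0}\rho_n^{-j}z_j\le\abs{\varphi(t)}^{-2}$. Also $z_0\to e^{-\sigma^2t^2}$ and $\sum_jz_j\to1$. With $z_*=\limsup_n\sum_{j\ge2}z_j$, it follows that
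\[
e^{-\sigma^2t^2}+\rho^{-1}(1-e^{-\sigma^2t^2})+(\rho^{-2}-\rho^{-1})z_*\le\abs{\varphi(t)}^{-2}=1+\tau^2t^2+o(t^2).
\]
Since $\rho^{-1}-1=1/\kappa$, this gives $z_*\le\rho(\kappa\tau^2-\sigma^2)t^2+o(t^2)$ as $t\to0$.

The parts of $\hat Z$ of orders zero and one add up to a statistic of the form $\sum_i\psi(X_i)$. Taking imaginary parts shows that $\sin(tS_n)/t$ is within $L_2$ distance $\sqrt{z_*}/\abs t+o(1)$ of a real statistic of that form. For $S\sim N(0,\sigma^2)$, the triangle inequality now gives
\[
\sqrt\nu\le\frac{\sqrt{z_*}}{\abs t}+\Big\{\E\Big(S-\frac{\sin tS}t\Big)^2\Big\}^{1/2}.
\]
Let $t\to0$.
\end{proof}

\section{Constructions for Efron's bootstrap}\label{app:examples}

Here the observations are uniform on $[0,1]$, $\rho=1-1/e$ and $\kappa=e-1$. The sample has no repeated value almost surely, whereas the resample has one with probability tending to one. For a law $\mu$, write $\mu^{-1}$ for its quantile function, set to zero at $0$ and $1$.

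Let $\chi_0,\chi_1,\ldots$ be the Rademacher functions, which are independent random signs under the uniform law. For $x\in[0,1]^n$, let $d(x)$ be the number of distinct values in $x$. Let $Y_k(x)$ be $\sqrt n$ times the average of $\chi_k$ over those values. Given their number, the distinct values of a resample form a simple random sample from $X$, and that number is $(\rho+o_P(1))n$. For fixed $p$, the central limit theorem for sampling without replacement therefore gives
\begin{equation}\label{eq:srs}
\Law^*\big((Y_k^*-Y_k)_{k\le p}\big)\wto N(0,\kappa^{-1}I)\quad\text{in probability}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:attain}]
(1) Failure of rigidity gives $a\ne0$ with $M\le eM^a$, where $M^a=M*\delta_a$. For $j\ge0$ define
\[
M_j=M^a+(-1/\kappa)^j(M-M^a).
\]
For even $j$ this is a convex combination of probability laws. For odd $j$, we have $M_j\ge\{1-(e-1)\kappa^{-j}\}M^a\ge0$. So each $M_j$ is a probability law.

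Let $j(x)$ count the distinct values of $x$ in $[0,1/n]$. Put $T_n(x)=a\ind\{j(x)\ge1\}$ if $d(x)=n$, and $T_n(x)=M_{j(x)}^{-1}(x_1)$ otherwise. Since $j(X)$ converges to a Poisson law of mean one, $T_n\wto e^{-1}\delta_0+(1-e^{-1})\delta_a$.

On the event $j(X)=k$, the pair $(j(X^*),X_1^*)$ converges conditionally to a $\mathrm{Bin}(k,\rho)$ variable $B$ and an independent uniform variable. Independence holds because the first draw affects $j(X^*)$ with probability at most $k/n$. Quantile functions are continuous almost everywhere, so $\Law^*(T_n^*)$ converges to $\E M_B$. Finally,
\[
\E(-1/\kappa)^B=(1-\rho-\rho/\kappa)^k=\ind\{k=0\}.
\]
Thus $\E M_B$ equals $M$ for $k=0$ and $M^a$ for $k\ge1$. In both cases $\Law^*(T_n^*-T_n)\wto M$.

(2) Take $T_n(x)=\sigma Y_0(x)+\ind\{d(x)<n\}(M')^{-1}(x_1)$. Then $T_n\wto N(0,\sigma^2)$. Discarding the first draw changes $Y_0^*$ by $O_P(n^{-1/2})$, so $Y_0^*$ and $X_1^*$ are asymptotically independent given $X$. The resampling limit follows from \eqref{eq:srs}.
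\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Theorem~\ref{thm:linear} with $\sigma=\tau=1$ gives $\nu\le\rho(\kappa-1)=e-3+2/e$.

\emph{Step 1: the statistic and its bootstrap.}
Put $b^2=\rho(\kappa-1)$, $a^2=1-b^2$, and
\[
T_{n,p}(x)=aY_0(x)+\frac b{\sqrt{2p}}\sum_{k=1}^p\Big\{Y_k(x)^2-\frac n{d(x)}\Big\}.
\]
Let $G_k\sim N(0,1)$ and $\zeta_k\sim N(0,1/\kappa)$ be independent. For fixed $p$,
\[
T_{n,p}\wto aG_0+\frac b{\sqrt{2p}}\sum_{k=1}^p(G_k^2-1).
\]
By \eqref{eq:srs}, the random law $\Law^*(T_{n,p}^*-T_{n,p})$ converges in distribution to the conditional law, given $(G_k)$, of
\[
a\zeta_0+\frac b{\sqrt{2p}}\sum_{k=1}^p\Big(2G_k\zeta_k+\zeta_k^2-\frac1\kappa\Big).
\]
As $p\to\infty$, the first limit tends to $N(0,1)$. By Lyapunov's theorem, the second tends almost surely to a centered normal law with variance
\[
\frac{a^2}\kappa+b^2\Big(\frac2\kappa+\frac1{\kappa^2}\Big)=\frac1\kappa+\frac{b^2}{\rho\kappa}=1 .
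\]
Let $p_n\to\infty$ sufficiently slowly, and put $T_n=T_{n,p_n}$. Then $T_n\wto N(0,1)$, and the bootstrap is consistent with $\theta_n=0$.

\emph{Step 2: the nonlinear variance.}
On the original sample, the quadratic term of $T_n$ is a degenerate U-statistic with variance $b^2(1-1/n)$. It is orthogonal to every statistic $\sum_i\psi(X_i)$. Since $\E T_n^2\to1$ and $T_n\wto N(0,1)$, the variables $T_n^2$ are uniformly integrable. Truncation therefore has no effect in the limit, and $\nu=b^2$.

\emph{Step 3: failure of asymptotic linearity.}
Split the sample into halves $X_I,X_J$, and take independent copies $X_I',X_J'$. The contrast
\[
T_n(X_I,X_J)-T_n(X_I',X_J)-T_n(X_I,X_J')+T_n(X_I',X_J')
\]
vanishes for every linear statistic. If $T_n$ were asymptotically linear, the contrast would tend to zero in probability, and hence in $L_2$ by uniform integrability. Direct expansion shows that its second moment tends to $2b^2>0$.
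\end{proof}

\begin{thebibliography}{99}
\small

\bibitem[Abadie and Imbens(2008)]{AbadieImbens2008}
A. Abadie and G. W. Imbens. On the failure of the bootstrap for matching estimators. \emph{Econometrica}, 76:1537--1557, 2008.

\bibitem[Abrevaya and Huang(2005)]{AbrevayaHuang2005}
J. Abrevaya and J. Huang. On the bootstrap of the maximum score estimator. \emph{Econometrica}, 73:1175--1204, 2005.

\bibitem[Andrews(2000)]{Andrews2000}
D. W. K. Andrews. Inconsistency of the bootstrap when a parameter is on the boundary of the parameter space. \emph{Econometrica}, 68:399--405, 2000.

\bibitem[Austern and Syrgkanis(2020)]{AusternSyrgkanis2020}
M. Austern and V. Syrgkanis. Asymptotics of the empirical bootstrap method beyond asymptotic normality. arXiv:2011.11248, 2020.

\bibitem[Beran(1997)]{Beran1997}
R. Beran. Diagnosing bootstrap success. \emph{Ann. Inst. Statist. Math.}, 49:1--24, 1997.

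\bibitem[Bickel and Freedman(1981)]{BickelFreedman1981}
P. J. Bickel and D. A. Freedman. Some asymptotic theory for the bootstrap. \emph{Ann. Statist.}, 9:1196--1217, 1981.

\bibitem[Chatterjee(2009)]{Chatterjee2009}
S. Chatterjee. Fluctuations of eigenvalues and second order Poincar\'e inequalities. \emph{Probab. Theory Related Fields}, 143:1--40, 2009.

\bibitem[Cs\"org\H{o} and Mason(1989)]{CsorgoMason1989}
S. Cs\"org\H{o} and D. M. Mason. Bootstrapping empirical functions. \emph{Ann. Statist.}, 17:1447--1471, 1989.

\bibitem[D\"umbgen(1993)]{Dumbgen1993}
L. D\"umbgen. On nondifferentiable functions and the bootstrap. \emph{Probab. Theory Related Fields}, 95:125--140, 1993.

\bibitem[Efron(1979)]{Efron1979}
B. Efron. Bootstrap methods: another look at the jackknife. \emph{Ann. Statist.}, 7:1--26, 1979.

\bibitem[Fang and Santos(2019)]{FangSantos2019}
Z. Fang and A. Santos. Inference on directionally differentiable functions. \emph{Rev. Econ. Stud.}, 86:377--412, 2019.

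\bibitem[Gin\'e and Zinn(1989)]{GineZinn1989}
E. Gin\'e and J. Zinn. Necessary conditions for the bootstrap of the mean. \emph{Ann. Statist.}, 17:684--691, 1989.

\bibitem[Gin\'e and Zinn(1990)]{GineZinn1990}
E. Gin\'e and J. Zinn. Bootstrapping general empirical measures. \emph{Ann. Probab.}, 18:851--869, 1990.

\bibitem[Good and Toulmin(1956)]{GoodToulmin1956}
I. J. Good and G. H. Toulmin. The number of new species, and the increase in population coverage, when a sample is increased. \emph{Biometrika}, 43:45--63, 1956.

\bibitem[Hall(1990)]{Hall1990}
P. Hall. Asymptotic properties of the bootstrap for heavy-tailed distributions. \emph{Ann. Probab.}, 18:1342--1360, 1990.

\bibitem[Hirano and Porter(2012)]{HiranoPorter2012}
K. Hirano and J. R. Porter. Impossibility results for nondifferentiable functionals. \emph{Econometrica}, 80:1769--1790, 2012.

\bibitem[Horowitz(2019)]{Horowitz2019}
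J. L. Horowitz. Bootstrap methods in econometrics. \emph{Annu. Rev. Econ.}, 11:193--224, 2019. Section numbers refer to arXiv:1809.04016.

\bibitem[Janssen and Pauls(2003)]{JanssenPauls2003}
A. Janssen and T. Pauls. How do bootstrap and permutation tests work? \emph{Ann. Statist.}, 31:768--806, 2003.

\bibitem[Last and Penrose(2017)]{LastPenrose2017}
G. Last and M. Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2017.

\bibitem[Last et~al.(2016)]{LPS2016}
G. Last, G. Peccati, and M. Schulte. Normal approximation on Poisson spaces: Mehler's formula, second order Poincar\'e inequalities and stabilization. \emph{Probab. Theory Related Fields}, 165:667--723, 2016.

\bibitem[Mammen(1992)]{Mammen1992}
E. Mammen. Bootstrap, wild bootstrap, and asymptotic normality. \emph{Probab. Theory Related Fields}, 93:439--455, 1992.

\bibitem[Politis and Romano(1994)]{PolitisRomano1994}
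D. N. Politis and J. P. Romano. Large sample confidence regions based on subsamples under minimal assumptions. \emph{Ann. Statist.}, 22:2031--2050, 1994.

\bibitem[Sen et~al.(2010)]{Sen2010}
B. Sen, M. Banerjee, and M. Woodroofe. Inconsistency of bootstrap: the Grenander estimator. \emph{Ann. Statist.}, 38:1953--1977, 2010.

\bibitem[van~der Vaart(1991)]{vdV1991}
A. W. van der Vaart. On differentiable functionals. \emph{Ann. Statist.}, 19:178--204, 1991.

\bibitem[Wu(1990)]{Wu1990}
C. F. J. Wu. On the asymptotic properties of the jackknife histogram. \emph{Ann. Statist.}, 18:1438--1452, 1990.

\bibitem[Wu(2000)]{Wu2000}
L. Wu. A new modified logarithmic Sobolev inequality for Poisson point processes and several applications. \emph{Probab. Theory Related Fields}, 118:427--438, 2000.

\bibitem[Xu(2026)]{Xu2026}
S. Xu. On the convolution theorem for directionally pathwise differentiable functionals. arXiv preprint, September 2026.

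\end{thebibliography}

\end{document}
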